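\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\usepackage[colorlinks=true, linkcolor=red, citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\al}{\alpha}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fK}{\mathfrak K}
\newcommand{\scrH}{\mathscr H}
\newcommand{\cN}{\mathcal N}
\newcommand{\bS}{\mathbf S}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\de}{\delta}
\newcommand{\ot}{\otimes}
\newcommand{\vot}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The factors of Thompson's groups]{The factors of R. Thompson's groups $T$ and $V$ are not isomorphic}
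\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the II$_1$ factors of the Thompson groups $T$ and $V$ are not isomorphic, even up to amplification.
Thus $F,T$ and $V$ have three different von Neumann algebras.
First, we exhibit a diffuse subalgebra of $L(V)$ that has spectral gap and a diffuse relative commutant.
Second, we show that $L(T)$ has no such subalgebra, and that $L(F)$ has no diffuse subalgebra with spectral gap at all.
The proof gives any subalgebra a support in the circle, and locates an endpoint of this support with the random partitions that underlie the representations of Brothier and Jones.
\end{abstract}

\maketitle

\section*{Introduction}
Consider Thompson's groups $F\subset T\subset V$, which act on the interval, the circle and the Cantor set \cite{CFP}, and their II$_1$ factors $L(F)\subset L(T)\subset L(V)$.
Jolissaint proved that $L(F)$ absorbs the hyperfinite II$_1$ factor $R$ \cite{Jolissaint}.
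Haagerup and Olesen proved that $T$ and $V$ are not inner amenable, so that $L(T)$ and $L(V)$ are full \cite{HO}.
This separates $L(F)$ from the other two factors.
To our knowledge no invariant was known to separate $L(T)$ from $L(V)$: both are prime \cite{dSDK}, have the Haagerup property \cite{Farley}, are not weakly amenable \cite{Fujiwara} and embed in an ultrapower of $R$ \cite{CJM}.

In this article we show that these two factors remember whether the space on which the group acts is connected.
The role of a clopen subset is played by a subalgebra with spectral gap in the sense of Popa \cite{Popa08,Popa12}.
Call a subgroup of $T$ \emph{micro-supported} if every nonempty open arc contains the support of one of its nontrivial elements.
Examples are $F$, $T$ and the Higman--Thompson groups $T_{n,r}$.

\begin{theorem}
Let $G\subset T$ be a micro-supported subgroup.
\begin{enumerate}
\item If a diffuse von Neumann subalgebra $B$ has spectral gap in $L(G)$, then $B'\cap L(G)$ is atomic.
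\item If $G\subset F$, then no diffuse von Neumann subalgebra has spectral gap in $L(G)$.
\item Every amplification of $L(V)$, and more generally of $L(V_{n,r})$, contains a diffuse von Neumann subalgebra with spectral gap whose relative commutant is diffuse.
\end{enumerate}
\end{theorem}

\begin{corollary}
No two of $L(F),L(T),L(V)$ are isomorphic, even after amplification or after tensoring with $R$.
Moreover, no $L(T_{n,r})$ is isomorphic to an amplification of an $L(V_{m,s})$.
\end{corollary}

In Section \ref{sec:gap}, we prove (3) by adapting the argument of Haagerup and Olesen.
We then show that spectral gap in $L(G)$ passes to a family of bimodules indexed by finite unions of arcs.
Combined with Farley's cocycle \cite{Farley}, this forces a subalgebra with spectral gap and a large commutant to fix an arc, in a suitable sense.

In Section \ref{sec:support}, we define the support of an arbitrary subalgebra as a commuting family of projections.
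Turning around the circle from a base point until we meet the support gives a projection-valued measure.

In Section \ref{sec:proof}, we prove (1) and (2).
Brothier and Jones constructed representations interpolating between the regular and the trivial one in order to reprove the Haagerup property of $T$ \cite{BJ}.
We read their vectors as almost invariant random partitions of the circle.
The arc of such a partition that contains the first point of the support is almost fixed by the subalgebra but is never fixed, and this contradicts the spectral gap.

\section{Definitions and notations}\label{sec:def}
We regard $T$ as a group of orientation preserving homeomorphisms of the circle $\bS=\R/\Z$, and $F$ as the stabilizer of $0$.
Let $D\subset\bS$ be the set of dyadic points.
For $n\geq 2$ and $r\geq 1$, the groups $T_{n,r}\subset V_{n,r}$ are defined like $T\subset V$ using $n$-ary forests with $r$ roots \cite{Brown}.
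Replace each $n$-ary vertex by a fixed binary tree with $n$ leaves, and join the roots by a fixed binary tree with $r$ leaves.
This conjugates $T_{n,r}$ to a micro-supported subgroup of $T$.

Throughout the article $G\subset T$ is a micro-supported subgroup.
A \emph{region} is a finite, possibly empty, union of closed arcs of positive length with endpoints in $D$.
We write $G_J$ for the subgroup of $G$ fixing the region $J$ pointwise, so that
$$G_{gJ}=gG_Jg^{-1},\qquad G_{J\cup K}=G_J\cap G_K,\qquad G_\bS=\{1\}.$$

A \emph{standard chart} of generation $n\geq 1$ is one of the maps
$$[0,1]\to\bS,\quad t\mapsto (j+t)/2^n,\qquad 0\leq j<2^n,$$
and its image is a \emph{standard arc}.
Let $S$ be the set of all standard charts and let $X:=\{g\circ x: g\in G,\ x\in S\}$, which is a countable $G$-set.
The image $I_x$ of $x\in X$ is a proper closed arc with endpoints in $D$.
If $y=(x_1,\dots,x_k)\in X^k$, then we put $I_y:=I_{x_1}\cup\dots\cup I_{x_k}$, and the stabilizer of $y$ is $G_{I_y}$.
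By convention $X^0$ is a point.

Put $d(g):=|S\triangle gS|$.
If $g$ is given by a pair of trees, then $g\circ x$ is standard for every $x\in S$ such that $I_x$ lies in the arc of a leaf of the source tree.
Hence $d(g)$ is finite.
Conversely, if $S\setminus g^{-1}S$ has $m$ elements, then $g$ is given by a pair of trees with $m+2$ leaves.
Hence $d$ is a proper function on $G$.
We have $d(g)=\Vert c(g)\Vert^2$, where $c(g):=1_{gS}-1_S\in\ell^2(X)$ is Farley's cocycle \cite{Farley}.

Let $M:=L(G)$, with trace $\tau$ and canonical unitaries $u_g$.
It acts on both sides of $\fH:=\ell^2(G)=L^2(M)$, and we write $\rho(g)\xi:=\xi u_g^{-1}$.
For $0<\al<1$ the function $\al^d$ is positive definite and defines a normal unital completely positive map
$$m_\al:M\to M,\quad u_g\mapsto \al^{d(g)}u_g.$$
This map extends to a compact operator on $\fH$, and $\Vert m_\al(a)-a\Vert_2\to 0$ as $\al\to1$ for every $a\in M$.

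Let $\pi$ be a unitary representation of $G$ on $\fK$.
We make $\fK\ot\fH$ into an $M$-bimodule by putting
\begin{equation}\label{eq:bimodule}
a(v\ot\xi):=v\ot a\xi,\qquad (v\ot \xi)u_g:=\pi(g^{-1})v\ot \xi u_g.
\end{equation}
The right action extends normally to $M$ by Fell's absorption principle.
For a countable $G$-set $Y$ and $\fK=\ell^2(Y)$ we denote this bimodule by $\scrH_Y$.
Its vectors are the square summable functions $\xi:Y\to\fH$, and $(\xi u_g)(y)=\xi(gy)u_g$.

Let $\cN_Y$ be the von Neumann algebra of bounded families $a=(a_y)_{y\in Y}$ of operators on $\fH$ satisfying
$$a_{gy}=\rho(g)a_y\rho(g)^*,\qquad g\in G,\ y\in Y.$$
It contains $M$ as the constant families.
It acts pointwise on $\scrH_Y$ and commutes with the right action of $M$.
For positive $a\in\cN_Y$ put
$$\Tr(a):=\sum_{y\in Y}\langle a_y\de_1,\de_1\rangle.$$
If $Y=G/H$, then evaluation at the coset $H$ identifies $\cN_Y$ with $\rho(H)'$.
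This is Jones' basic construction for $L(H)\subset M$, and $\Tr$ is its canonical trace, see \cite[Appendix F]{BO}.
In general $\cN_Y$ is the product of these algebras over the orbits.
Thus $\Tr$ is a normal faithful semifinite trace.
The map $a\mapsto (a_y\de_1)_y$ identifies $L^2(\cN_Y,\Tr)$ with $\scrH_Y$, as a left $\cN_Y$-module and a right $M$-module.
For a region $J$ we write $\cN_J:=\rho(G_J)'\subset B(\fH)$, and $\Tr_J$ for the trace that it inherits from $\cN_{G/G_J}$.

All von Neumann subalgebras are unital.
Given a subalgebra $B$, a vector $\xi$ of a bimodule is \emph{$B$-central} if $b\xi=\xi b$ for all $b\in B$.
A functional on an algebra containing $B$ is \emph{$B$-central} if it is invariant under conjugation by the unitaries of $B$.

\section{Spectral gap}\label{sec:gap}
Recall that a von Neumann subalgebra $B$ of a tracial von Neumann algebra $N$ has \emph{spectral gap} in $N$ if there are $\kappa>0$ and a finite set $\Sigma$ of unitaries of $B$ such that
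\begin{equation}\label{eq:gap}
\kappa\Vert \xi-P\xi\Vert^2\leq \sum_{b\in\Sigma}\Vert b\xi-\xi b\Vert^2
\end{equation}
for all $\xi\in L^2(N)$, where $P$ is the orthogonal projection onto the $B$-central vectors \cite{Popa12}.

We start with the third part of the theorem.
As in \cite{HO}, we use a nonamenable subgroup in which the relevant centralizers are amenable.

\begin{lemma}\label{lem:V}
Every amplification of $L(V_{n,r})$ contains a free group factor that has spectral gap and a diffuse relative commutant.
\end{lemma}

\begin{proof}
The group $W:=V_{n,r}$ acts by prefix replacements on the Cantor set $C=\{1,\dots,r\}\times\{1,\dots,n\}^\N$.
Let $\Gamma$ be the free group of rank $n$ and $\partial\Gamma$ its space of infinite reduced words.
The first letter of such a word can take $2n$ values, and each later letter can take $2n-1$ values once its predecessor is known.
Encode the first letter by one of $2n$ disjoint cylinders of $C$ whose union $U$ is not all of $C$.
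Encode each later letter, given its predecessor, by a leaf of a fixed $n$-ary tree with $2n-1$ leaves.
This identifies $\partial\Gamma$ with $U$, and $\Gamma$ acts on $U$ by prefix replacements.
Extending by the identity outside $U$ we obtain $\Gamma\subset W$.

The pointwise stabilizer $W_U$ of $U$ is infinite and commutes with $\Gamma$.
We claim that the centralizer in $\Gamma$ of any $g\in W\setminus W_U$ is cyclic.
Each $\gamma\in\Gamma\setminus\{1\}$ has a unique attracting fixed point $\gamma^+\in C$, which attracts all points of $U$ but one.
If $g$ commutes with $\gamma$, then it fixes $\gamma^+$.
If the centralizer were not cyclic, then its elements would have infinitely many attracting points.
A nontrivial replacement of a single prefix has at most one fixed point, so $g$ is the identity near all but finitely many of its fixed points.
Thus $g$ would be the identity near $\gamma^+$ for some $\gamma$ commuting with it.
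The equalities $g=\gamma^{-k}g\gamma^k$ then give $g\in W_U$, which proves the claim.

The conjugation representation of $\Gamma$ on $\ell^2(W\setminus W_U)$ is therefore weakly contained in the regular representation, and has no almost invariant vectors.
Hence $B:=L(\Gamma)$ has spectral gap in $N:=L(W)$, and $B'\cap N=L(W_U)$ is diffuse.

Any amplification of $N$ can be written as $pM_k(N)p$ with $p$ a projection of $M_k(L(W_U))$.
It contains the copy $(1\ot B)p$ of $B$, which commutes with the diffuse algebra $pM_k(L(W_U))p$.
As a $B$-bimodule, $L^2(pM_k(N)p)$ is contained in a multiple of $L^2(N)$, so \eqref{eq:gap} still holds.
\end{proof}

We now return to $M=L(G)$.
The idea of carrying a spectral gap to the bimodules that are weakly contained in the trivial one comes from work of Bannon, Marrakchi and Ozawa and of Isono and Marrakchi \cite{BMO,IM}.

\begin{lemma}\label{lem:transfer}
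Assume that $B\subset M$ has spectral gap.
Then \eqref{eq:gap} holds in every bimodule $\scrH_{X^k}$, with the same $\kappa$ and $\Sigma$.
\end{lemma}

\begin{proof}
Let $\fA\subset B(\fH)$ be the C$^*$-algebra generated by the left and right actions of $M$.
We first show that the two actions of $M$ on $\scrH_{X^k}$ define a representation of $\fA$.
Fix $y\in X^k$, put $J:=I_y$ and let $E:M\to L(G_J)$ be the trace preserving conditional expectation.
The vector $\zeta:=\de_y\ot\de_1$ generates the summand $\scrH_{Gy}$ and satisfies
$$\langle a\zeta a',\zeta\rangle=\tau(E(a)E(a')),\qquad a,a'\in M.$$

Let $\Lambda$ be the group of elements of $G$ supported in $J$.
It commutes with $G_J$.
If $h\in G\setminus G_J$, then there is an open arc $I\subset J$ disjoint from $hI$.
The elements of $G$ supported in $I$ form a nontrivial torsion-free group, in which only the identity commutes with $h$.
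Hence all orbits of the conjugation action of $\Lambda$ on $G\setminus G_J$ are infinite.
For an action without finite orbits, any finite set is disjoint from one of its translates \cite{Neumann}.
We thus find $g_n\in\Lambda$ such that $g_nhg_n^{-1}$ leaves every finite set, for each $h\in G\setminus G_J$.
It follows that
$$\langle a\de_{g_n}a',\de_{g_n}\rangle=\tau(a\,u_{g_n}a'u_{g_n}^*)\longrightarrow \tau(E(a)E(a'))$$
when $a,a'$ are canonical unitaries.
Both sides are bounded by $\Vert a\Vert_2\Vert a'\Vert_2$, so the convergence holds for all $a,a'\in M$.
The vector state of $\zeta$ is therefore a pointwise limit of states of $\fA$.
Summing over the orbits gives the desired representation $\sigma$ of $\fA$ on $\scrH_{X^k}$.

For $b\in B$ let $\partial_b\in\fA$ be the operator $\xi\mapsto b\xi-\xi b$, and put $\Delta:=\sum_{b\in\Sigma}\partial_b^*\partial_b$.
On $\fH$ we have
$$\Delta\geq\kappa(1-P)\quad\text{ and }\quad \partial_bP=0\ \text{ for all } b\in B.$$
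Thus $P$ is the spectral projection of $\Delta$ at an isolated point of its spectrum, and belongs to $\fA$.
Applying $\sigma$ to the two relations shows that $\sigma(P)$ is the projection onto the $B$-central vectors of $\scrH_{X^k}$ and that \eqref{eq:gap} holds there.
\end{proof}

The next lemma is Popa's spectral gap argument \cite{Popa08} for the Gaussian deformation of a cocycle \cite{PS}.

\begin{lemma}\label{lem:central}
Assume that $B\subset M$ has spectral gap and that $B'\cap M$ is not atomic.
Then $\scrH_{X^k}$ contains a nonzero $B$-central vector for some $k\geq1$.
\end{lemma}

\begin{proof}
Equip $\R^X$ with the product of standard Gaussian measures, and write $(\gamma_x)_{x\in X}$ for the coordinate functions.
Put $\widetilde M:=L^\infty(\R^X)\rtimes G$.
Since $c$ is a cocycle, the formula
$$\theta_t(u_g):=\exp\Big(it\sum_{x\in X} c(g)(x)\gamma_x\Big)u_g$$
defines a trace preserving embedding $\theta_t:M\to\widetilde M$ for each $t>0$.
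Its composition with the conditional expectation onto $M$ is $m_\al$, where $\al=\exp(-t^2/2)$.
In particular $\Vert\theta_t(a)-a\Vert_2\to0$ as $t\to 0$ for every $a\in M$.
The representation of $G$ on the functions of mean zero in $L^2(\R^X)$ is the sum of the symmetric powers of $\ell^2(X)$ of degree $k\geq1$.
Hence the $M$-bimodule $L^2(\widetilde M)\ominus L^2(M)$ embeds in $\bigoplus_{k\geq1}\scrH_{X^k}$.

Suppose that the conclusion fails, so that $P=0$ on this bimodule.
Let $w\in B'\cap M$ with $\Vert w\Vert\leq1$.
The vector $\theta_t(w)-m_\al(w)$ is the image of $\theta_t(w)$ under the $M$-bimodular projection onto $L^2(\widetilde M)\ominus L^2(M)$.
Since $\theta_t(w)$ commutes with $\theta_t(B)$, Lemma \ref{lem:transfer} gives
\begin{align*}
\kappa\big(\Vert w\Vert_2^2-\Vert m_\al(w)\Vert_2^2\big)&\leq\sum_{b\in\Sigma}\Vert b\theta_t(w)-\theta_t(w)b\Vert_2^2\\
&\leq 4\sum_{b\in\Sigma}\Vert \theta_t(b)-b\Vert_2^2.
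\end{align*}
There is a nonzero projection $p\in B'\cap M$ such that $p(B'\cap M)p$ is diffuse.
Let $w$ run through a sequence of unitaries of this corner tending weakly to zero.
By compactness of $m_\al$ the left-hand side tends to $\kappa\tau(p)$.
Letting then $t$ tend to zero gives a contradiction.
\end{proof}

\section{The support of a subalgebra}\label{sec:support}
Fix a diffuse von Neumann subalgebra $B\subset M$.
For a region $J$, the projections of $B'\cap\cN_J$ of finite trace form an upward directed set.
We denote its supremum by $z_J\in B(\fH)$.
Recall that $z_J\neq0$ precisely when a corner of $B$ embeds in $L(G_J)$ inside $M$ in the sense of Popa \cite{Popa06}.
One should think of $z_J$ as the event that $B$ fixes $J$ pointwise.
It commutes with $B$, and we have $z_{gJ}=\rho(g)z_J\rho(g)^*$ because conjugation by $\rho(g)$ fixes $M$ and carries $\Tr_J$ to $\Tr_{gJ}$.

\begin{lemma}\label{lem:support}
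Let $J,K$ be regions.
\begin{enumerate}
\item[(a)] If $\zeta\in\scrH_{X^k}$ is $B$-central, then $\zeta(y)\in z_{I_y}\fH$ for all $y\in X^k$.
\item[(b)] If $J\subset K$, then $z_K\leq z_J$.
\item[(c)] We have $z_Kz_J=z_{J\cup K}$.
\item[(d)] We have $z_\bS=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be a $B$-central normal positive functional on $\cN_J$.
Its density with respect to $\Tr_J$ commutes with $B$, and the spectral projections of this density away from zero have finite trace.
Therefore,
\begin{equation}\label{eq:functional}
\varphi(1-z_J)=0.
\end{equation}

To get (a), apply \eqref{eq:functional} to the vector functional of $\zeta|_{Gy}$ on $\cN_{Gy}\simeq\cN_{I_y}$.

If $J\subset K$, then $\cN_J\subset\cN_K$.
Given a projection $q\in B'\cap\cN_K$ of finite trace, apply \eqref{eq:functional} to the functional $a\mapsto\Tr_K(qaq)$ on $\cN_J$.
We obtain $q\leq z_J$, which proves (b).

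We now prove (c).
Consider projections of finite trace $p\in B'\cap\cN_J$ and $q\in B'\cap\cN_K$.
We view them as families $(p_y)$ and $(q_{y'})$ indexed by $G/G_J$ and $G/G_K$.
Let $h\in L^1(M)$ be the positive element satisfying $\tau(ha)=\Tr_K(qaq)$ for all $a\in M$.
It commutes with $B$, so the projections $r_n:=1_{[0,n]}(h)$ belong to $B'\cap M$, and they increase to $1$.
For $a\in M$ we have
$$\sum_{y'}\Vert q_{y'}r_na\de_1\Vert^2=\Tr_K(qr_naa^*r_nq)=\tau(hr_naa^*r_n)\leq n\Vert a\de_1\Vert^2.$$
By density the inequality holds with any vector of $\fH$ in place of $a\de_1$.
Hence,
$$\sum_{y,y'}\Vert q_{y'}r_np_y\de_1\Vert^2\leq n\sum_y\Vert p_y\de_1\Vert^2=n\Tr_J(p)<\infty.$$
The pair of trivial cosets has stabilizer $G_{J\cup K}$.
Restricting the sum to its orbit shows that $a_n:=qr_np\in B'\cap\cN_{J\cup K}$ is square integrable for $\Tr_{J\cup K}$.
The spectral projections of $a_na_n^*$ away from zero thus have finite trace, and so $(1-z_{J\cup K})qr_np=0$.
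Taking successively the strong limits in $n$, $p$ and $q$ gives $z_Kz_J=z_{J\cup K}z_Kz_J$.
By (b) the right-hand side is $z_{J\cup K}$.

Finally, $\cN_\bS$ is $B(\fH)$ with its usual trace.
A diffuse algebra has no nonzero normal representation of finite dimension, which gives (d).
\end{proof}

Fix a base point $o\in D$.
For a dyadic number $0<t\leq 1$ put $f_o(t):=z_{[o,o+t]}$, and put $f_o(0):=1$.
By Lemma \ref{lem:support} these projections decrease from $f_o(0)=1$ to $f_o(1)=0$.
Let $I$ be a proper closed arc of positive length with endpoints in $D$.
If $o$ is not in the interior of $I$, then $I=[o+t,o+t']$ with $0\leq t<t'\leq 1$, and we define
$$s_{o,I}:=f_o(t)-f_o(t').$$
Otherwise $o$ cuts $I$ into two arcs $I_1,I_2$ of the previous kind and we define $s_{o,I}:=s_{o,I_1}+s_{o,I_2}$.
One should think of $s_{o,I}$ as the event that the first point of the support of $B$ after $o$ lies in $I$.

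The $s_{o,I}$ are projections commuting with $B$, and $I\mapsto s_{o,I}$ is finitely additive.
Arcs with disjoint interiors give orthogonal projections, and the projections of a finite partition of the circle into arcs add up to $1$.
Since $G$ preserves the cyclic order, we have
\begin{equation}\label{eq:covariance}
s_{go,gI}=\rho(g)s_{o,I}\rho(g)^*,\qquad g\in G.
\end{equation}
Moreover,
\begin{equation}\label{eq:orthogonal}
s_{o,I}\,z_I=0.
\end{equation}
Indeed, if $I=[o+t,o+t']$ as above, then Lemma \ref{lem:support}(c) gives $f_o(t)z_I=f_o(t')=f_o(t')z_I$.
The other case follows since $z_I\leq z_{I_1}$ and $z_I\leq z_{I_2}$.

\section{Absence of spectral gap}\label{sec:proof}
We keep the diffuse subalgebra $B\subset M$ and its projections $s_{o,I}$.
Let $Z:=\{0,1\}^X$ be the $G$-space of subsets of $X$.
For $0<\al<1$ let $\nu_\al$ be the law of the random subset of $S$ that contains each standard chart independently with probability $1-\al^2$.
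Choose a convex combination $\mu_\al$ of all the translates $g\nu_\al$, $g\in G$, with positive weights.
It is quasi-invariant, so we have the Koopman representation $\pi_\al$ of $G$ on $\fK_\al:=L^2(Z,\mu_\al)$.
Consider the unit vector $v_\al:=(d\nu_\al/d\mu_\al)^{1/2}$.
The product measures $\nu_\al$ and $g\nu_\al$ differ only at the coordinates in $S\triangle gS$.
At each of them one measure gives mass $1$ to the value $0$ and the other gives it mass $\al^2$.
Therefore,
\begin{equation}\label{eq:coefficient}
\langle\pi_\al(g)v_\al,v_\al\rangle=\al^{d(g)}.
\end{equation}

For $\omega\in Z$, let $\Max(\omega)$ be the set of $x\in\omega$ such that $I_x$ is not contained in $I_{x'}$ for any other $x'\in\omega$.
Note that $\Max(g\omega)=g\Max(\omega)$.
The corresponding arcs need not cover the circle, but the next lemma says that they catch the first point of the support.

\begin{lemma}\label{lem:partition}
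For $\mu_\al$-almost every $\omega$ and every $o\in D$, the projections $s_{o,I_x}$ with $x\in\Max(\omega)$ are mutually orthogonal and add up to $1$.
\end{lemma}

\begin{proof}
By \eqref{eq:covariance} the set of $\omega$ with this property is $G$-invariant, so it suffices to show that it is conull for $\nu_\al$.
Since $D$ is countable we may fix $o$.
If $\omega\subset S$, then the arcs $I_x$ with $x\in\Max(\omega)$ have disjoint interiors.
Their projections are thus orthogonal, and we write $Q_\omega$ for their sum.

A standard arc $I$ of generation $n$ is contained in exactly $n$ standard arcs, itself included.
With probability $1-\al^{2n}$ it is therefore contained in $I_x$ for some $x\in\Max(\omega)$, and in that case $s_{o,I}\leq Q_\omega$.
Summing over the standard arcs of generation $n$, we obtain for every $\xi\in\fH$ that
$$\int\Vert Q_\omega\xi\Vert^2d\nu_\al(\omega)\geq(1-\al^{2n})\sum_I\Vert s_{o,I}\xi\Vert^2=(1-\al^{2n})\Vert\xi\Vert^2.$$
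Letting $n$ tend to infinity gives $Q_\omega\xi=\xi$ almost surely.
We conclude by separability of $\fH$.
\end{proof}

We can now prove the first two parts of the theorem.
Suppose that $B$ has spectral gap in $M$, with data $\kappa$ and $\Sigma$.
Suppose moreover that $B'\cap M$ is not atomic or that $G\subset F$.
We must reach a contradiction.

In both cases there is a $G$-set $Y=X^k$ with an equivariant map $o:Y\to D$ and a $B$-central unit vector $\xi\in\scrH_Y$.
In the first case we use Lemma \ref{lem:central} and put $o(x_1,\dots,x_k):=x_1(0)$.
In the second case we take $k=0$, $o=0$ and $\xi=\de_1$.

By \eqref{eq:covariance}, the family $s:=(s_{o(y),I_x})_{(y,x)}$ is a projection of $\cN_{Y\times X}$.
If $\zeta\in\scrH_{Y\times X}$ is $B$-central, then $\zeta(y,x)\in z_{I_x}\fH$ by Lemma \ref{lem:support}(a) and (b), and so $s\zeta=0$ by \eqref{eq:orthogonal}.
The range of $s$ is thus orthogonal to the $B$-central vectors.
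Since $Y\times X=X^{k+1}$, Lemma \ref{lem:transfer} gives
\begin{equation}\label{eq:gapunder}
\kappa\Vert\zeta\Vert^2\leq\sum_{b\in\Sigma}\Vert b\zeta-\zeta b\Vert^2\quad\text{ for all }\zeta\in s\scrH_{Y\times X}.
\end{equation}
We will construct unit vectors that violate this inequality.

Consider $\fK_\al\ot\scrH_Y$ and $\fK_\al\ot\scrH_{Y\times X}$ with the bimodule structures \eqref{eq:bimodule} given by the tensor product representations.
We view their vectors as $\fH$-valued functions on $Z\times Y$ and $Z\times Y\times X$.
Define a map $\Psi$ from the first space to the second by
$$(\Psi\zeta)(\omega,y,x):=\begin{cases} s_{o(y),I_x}\,\zeta(\omega,y) & \text{ if } x\in\Max(\omega);\\ 0&\text{ otherwise.}\end{cases}$$
It is an isometry by Lemma \ref{lem:partition}, and $(1\ot s)\Psi=\Psi$.
It intertwines the left actions of $B$, because the projections $s_{o,I}$ commute with $B$.
It intertwines the right actions of each $u_g$, by \eqref{eq:covariance} and the equivariance of $o$ and $\Max$.
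By normality it intertwines the right actions of $M$.

Put $\eta_\al:=\Psi(v_\al\ot\xi)$.
Formula \eqref{eq:coefficient} gives
$$\langle (v_\al\ot\xi)a,v_\al\ot\xi'\rangle=\langle\xi\, m_\al(a),\xi'\rangle,\qquad \xi'\in\scrH_Y,$$
first for $a=u_g$ and then for all $a\in M$ by normality.
If $b\in\Sigma$, then $b\xi=\xi b$ and hence
\begin{equation}\label{eq:almost}
\Vert b\eta_\al-\eta_\al b\Vert^2=2-2\re\langle\xi\, m_\al(b),\xi b\rangle\longrightarrow 0\quad\text{ as }\al\to1.
\end{equation}
Here we used that $m_\al(b)$ is bounded in norm and tends to $b$ for $\Vert\cdot\Vert_2$.

It remains to forget the variable $\omega$.
Consider the normal state
$$\varphi_\al(a):=\langle(1\ot a)\eta_\al,\eta_\al\rangle,\qquad a\in\cN_{Y\times X},$$
and its density $h_\al$ with respect to $\Tr$.
Since $\varphi_\al(s)=1$, the unit vector
$$\zeta_\al:=h_\al^{1/2}\in L^2(\cN_{Y\times X},\Tr)=\scrH_{Y\times X}$$
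lies in the range of $s$.
The operators $1\ot a$ commute with the right action of $M$, so for $b\in\Sigma$ we have $\varphi_\al(a)=\langle(1\ot a)(\eta_\al b),\eta_\al b\rangle$.
Consequently,
$$|\varphi_\al(b^*ab)-\varphi_\al(a)|\leq 2\Vert a\Vert\,\Vert b\eta_\al-\eta_\al b\Vert.$$
The Powers--St{\o}rmer inequality states that $\Vert h^{1/2}-h'^{1/2}\Vert_2^2\leq\Vert h-h'\Vert_1$ for positive integrable $h,h'$, see \cite[Lemma 2.10]{Haagerup}.
It yields
$$\Vert b\zeta_\al-\zeta_\al b\Vert^2\leq\Vert bh_\al b^*-h_\al\Vert_1\leq2\Vert b\eta_\al-\eta_\al b\Vert.$$
By \eqref{eq:almost} this contradicts \eqref{eq:gapunder} when $\al$ is close to $1$.
Parts (1) and (2) of the theorem follow, and part (3) is Lemma \ref{lem:V}. \qed

\medskip

We now deduce the corollary.
Parts (1) and (3) show that $L(T_{n,r})$ is not isomorphic to an amplification of $L(V_{m,s})$.
This applies in particular to $L(T)$ and $L(V)$.
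These two factors are full \cite{HO}, and Popa proved that if $N_1,N_2$ are full II$_1$ factors with $N_1\vot R\simeq N_2\vot R$, then $N_1$ is isomorphic to an amplification of $N_2$ \cite{PopaICM}.
Hence $L(T)\vot R$ and $L(V)\vot R$ are not isomorphic.
A full II$_1$ factor $N$ has spectral gap in itself \cite[Theorem 2.1]{Connes}, and thus in $N\vot R$.
Since $L(F)\vot R\simeq L(F)$ \cite{Jolissaint}, part (2) shows that $L(F)\vot R$ is isomorphic to neither $L(T)\vot R$ nor $L(V)\vot R$.
Finally, amplifying a II$_1$ factor does not change the isomorphism class of its tensor product with $R$. \qed

\begin{remark}
The vector $v_\al$ is a measure theoretic form of the vector used in \cite[Section 3]{BJ}.
There it is expanded as a sum over rooted subtrees, and the squares of the coefficients give the law of the tree obtained by stopping at each vertex with probability $1-\al^2$.
The leaves of this random tree correspond to $\Max(\omega)$, except that we never stop at the root.
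Accordingly, the positive definite function of Brothier and Jones equals $\al^{d(g)+2}$ for $g\neq1$ in $T$.
Our proof uses more than this function: the isometry $\Psi$ needs the partition $\Max(\omega)$ to be exactly equivariant.
\end{remark}

\begin{remark}
By the argument of the corollary, $L(F)$ has no full II$_1$ tensor factor.
Yet it is not hyperfinite, since $F$ is not amenable \cite{OpenAI,KL}.
We did not use this last result.
Central sequences and McDuff decompositions of $L(F)$ are studied in \cite{JW} by a method derived from its proof.
\end{remark}

The charts, the cocycle, the projections $z_J$ and the random partitions all make sense for $V$.
What fails for $V$ is \eqref{eq:covariance}, since $V$ does not preserve the cyclic order that singles out a first point of the support.
Our invariant also depends on the ambient factor, because a subalgebra may lose its spectral gap in a larger algebra.
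For this reason we do not decide whether $L(V)$ embeds in $L(T)$.

\end{document}
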